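\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lt}{\mathfrak{t}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\vol}{\operatorname{vol}}
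\newcommand{\Bun}{\mathrm{Bun}}

\title{Blowup equations for an arbitrary simple gauge group and spectral flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the blowup equations of Nakajima and Yoshioka, in the topologically trivial sector, for the instanton partition function of pure four-dimensional gauge theory with any simple gauge group. They were known in type A and have served as a conjecture in the other types. They determine the partition function by an explicit recursion.

We first decompose the tensor product of a Verma module with the basic module of an affine Lie algebra, and treat the result like a module over a lattice vertex algebra. Spectral flow permutes the summands, and its cocycle yields the coefficients of the blowup formula. This gives a blowup equation in the presence of a surface defect. We then remove the defect by localization on the affine Grassmannian.
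\end{abstract}

\tableofcontents

\section*{Introduction}

This paper concerns the equivariant volumes of the moduli spaces of framed instantons on the plane, and the equations they acquire when the origin is blown up. We show that these equations hold for every simple group, and that they come from the representation theory of the Langlands dual affine Lie algebra.

Let $G$ be a simple, simply connected complex group, with maximal torus $T$, root system $\Phi$, coroot lattice $Q$ and dual Coxeter number $\check h$. Normalize the invariant form on $\Lt=\mathrm{Lie}(T)$ so that short coroots have square length $2$. Let $\cU^d$ be the Uhlenbeck space of framed $G$-bundles on the plane with instanton number $d$. The torus $T\times\mathbb{G}_m^2$ acts on it, with equivariant parameters $a\in\Lt$ and $\e_1,\e_2$. The partition function of Nekrasov \cite{Nek03} is
\[
Z(\e_1,\e_2,a;q)=\sum_{d\geq0}Z_d\,q^d,\qquad Z_d=\int_{\cU^d}1 .
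\]
For $k\in Q$ and $m,n\geq0$, put
\begin{align*}
\ell_k&=\prod_{\substack{\alpha\in\Phi\\ \alpha(k)>0}}\Bigg(\prod_{\substack{i,j\geq1\\ i+j\leq\alpha(k)}}(\alpha(a)+i\e_1+j\e_2)\prod_{\substack{i,j\geq0\\ i+j<\alpha(k)}}(-\alpha(a)-i\e_1-j\e_2)\Bigg),\\
\xi_{k,m,n}&=(k,a)+\tfrac12(k,k)(\e_1+\e_2)+m\e_1+n\e_2,\\
Z_{k,m,n}&=\ell_k^{-1}\,Z_m(\e_1,\e_2-\e_1,a+\e_1k)\,Z_n(\e_1-\e_2,\e_2,a+\e_2k).
\end{align*}

\begin{introtheorem}[Theorem \ref{thm:blowup}]\label{A}
For every simple group $G$, every $d\geq0$ and every $0\leq j\leq 2\check h-1$,
\[
\sum_{\frac12(k,k)+m+n=d}\xi_{k,m,n}^{\,j}\,Z_{k,m,n}=\delta_{j,0}\,Z_d .
\]
\end{introtheorem}

The equations for $j=0,1,2$ express $Z_d$ through $Z_0,\dots,Z_{d-1}$ (Corollary \ref{cor:recursion}). Our second result concerns the partition function $\Psi$ of bundles with a reduction to a Borel subgroup along a coordinate line, that is, with a full surface defect. The operators $\sS_k$ appearing in it are defined in \S\ref{sec:roots}: up to an explicit factor, they substitute $a+\e_1k$ for $a$.

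\begin{introtheorem}[Theorem \ref{thm:defect}]\label{B}
For every simple group $G$,
\[
\Psi(\e_1,\e_2,a)=\sum_{k\in Q}\frac{q^{(k,k)/2}}{\ell_k}\,Z(\e_1-\e_2,\e_2,a+\e_2k;q)\;\sS_k\Psi(\e_1,\e_2-\e_1,a).
\]
Moreover, the $Z_n$ are, up to sign and a change of variables, the squared norms of explicit vectors in a Goddard--Kent--Olive multiplicity space.
\end{introtheorem}

We now recall what was known. Nakajima and Yoshioka proved Theorem \ref{A} for $\mathrm{SL}_n$ and deduced from it Nekrasov's conjecture on the Seiberg--Witten prepotential \cite{NY05}. Their proof uses the smooth moduli spaces of framed torsion free sheaves on the blown-up plane. No such spaces are available for other groups, and in \S9 of \textit{loc.\ cit.} the equations for a general group are obtained only under assumptions on the Uhlenbeck spaces of the blowup. Nekrasov's conjecture was later proved for all $G$ by another method \cite{Bra04,BE06}. The blowup equations have been tested, and used to compute with exceptional groups, in \cite{KS12,KKL+19}. To our knowledge they had not been proved outside type A.

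Their relation with the coset construction of \cite{GKO86} was found for $\mathrm{SL}_2$ by Bershtein, Feigin and Litvinov \cite{BFL16}. The vertex algebras involved were generalized in \cite{ACF22}. Blowup relations with a surface defect were proposed in \cite{Nek24,JN20}, and were derived for $\mathfrak{sl}_2$ from the coset construction by Bershtein, Feigin and Trufanov \cite{BFT24}. The latter is the work closest to our Section \ref{sec:flow}.

Our lattice viewpoint is close to that of Simon \cite{Sim25}. He regards a decomposition of Peter--Weyl type as that of a lattice vertex algebra, with highest weight modules playing the part of Fock spaces, so that the modules of interest are spectral flows of a single one. He combines this with a shift of level, under which the equivariant $\mathcal W$-algebra becomes the tensor product of an affine vertex algebra and a level one algebra. We use none of his theorems, but we work with the corresponding tensor product of modules: a Verma module times the basic module.

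The summands of this tensor product are indexed by a lattice point and an energy. Translations of the affine Weyl group, that is, spectral flows, carry the summands over the origin to all the others. The whole decomposition is therefore governed by one series $\cN$, and the cocycle of the flow produces $\ell_k$ (Section \ref{sec:flow}). A similar lattice structure appears in Section \ref{sec:forget}. There we show that each coefficient of $\Psi$ in $q$ is a finite combination of spectral flows of one Whittaker function, and that adding up the coefficients of this combination gives $Z$. In Section \ref{sec:proof}, the symmetry $\e_1\leftrightarrow\e_2$ forces $\cN$ to be $Z$ as well. No moduli space on the blowup is needed. The main external inputs are the construction of Uhlenbeck spaces \cite{BFG06} and a theorem of Braverman \cite{Bra04}, both recalled in Section \ref{sec:partition}. Section \ref{sec:further} lists some questions that we leave open.

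\section{Conventions and notations}

We work over $\C$. Let $\K$ be the field of rational functions of $(\e_1,\e_2,a)$.

\subsection{Root data}\label{sec:roots}

Fix a Borel subgroup $B\supset T$, with unipotent radical $N$ and opposite unipotent group $N^-$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\check\alpha_i$ the simple coroots, $\omega_i$ the fundamental weights and $\vartheta$ the highest root. Then $(\check\vartheta,\check\vartheta)=2$ and the lattice $Q$ is even. Let $V_i$ be the fundamental $G$-modules, with highest weight vectors $v_i$. A property holds for \emph{sufficiently dominant} $\beta\in Q$ if it holds whenever all the $\alpha_i(\beta)$ are large.

Let $\widehat\Lt=\Lt\oplus\C\delta\oplus\C\Lambda$, where $\delta$ and $\Lambda$ are isotropic, orthogonal to $\Lt$, and $(\delta,\Lambda)=1$. Put $\check\alpha_0=\delta-\check\vartheta$. For $0\leq i\leq r$ and $v\in\widehat\Lt$, set
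\[
c_i=\tfrac12(\check\alpha_i,\check\alpha_i),\qquad \alpha_i(v)=c_i^{-1}(v,\check\alpha_i),\qquad s_i(v)=v-\alpha_i(v)\check\alpha_i .
\]
An element $\theta=d\delta+\beta$ of $Q\oplus\Z\delta$ is also written $\sum_{i=0}^r\theta_i\check\alpha_i$. Thus $\theta_0=d$ and $\theta_i=\omega_i(\beta)+d\,\omega_i(\check\vartheta)$. We write $\theta\geq0$ if all $\theta_i\geq0$, and $|\theta|=\sum\theta_i$, so that $|\delta|=\check h$. To $\theta$ we attach the monomial $y^\theta=q^dy^\beta$.

The $s_i$ generate the affine Weyl group $\widehat W$. It contains the translations
\[
\tau_k(v)=v-(v,\delta)k+\big((v,k)-\tfrac12(k,k)(v,\delta)\big)\delta,\qquad k\in Q .
\]
The real affine roots are the linear forms $\alpha^{[s]}=\alpha+s(\delta,\cdot)$, for $\alpha\in\Phi$ and $s\in\Z$. Such a root is positive if $s>0$, or if $s=0$ and $\alpha>0$. We have $\tau_k\alpha^{[s]}=\alpha^{[s+\alpha(k)]}$.

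We put $\ba=a+\e_2\Lambda$, and regard elements of $\K$ as functions of $\e_1$ and of $\ba$ modulo $\delta$.

For $n\in\Z$, define $[x]_n$ by $[x]_0=1$ and $[x]_{n+1}=(x+(n+1)\e_1)[x]_n$. Then $[x]_{m+n}=[x]_m[x+m\e_1]_n$. For a series $F$ in the $y^\theta$ with coefficients in $\K$, and $k\in Q$, set
\[
(\sS_kF)(a)=g_k(a)\,y^k\,F(a+\e_1k),\qquad g_k(a)=\prod_{\alpha>0}\frac{1}{[\alpha(a)]_{\alpha(k)}} .
\]
It follows that $\sS_k\sS_\nu=\sS_{k+\nu}$.

\subsection{Equivariant volumes}

Let $\T=T\times\mathbb{G}_m^2$ and let $X$ be a $\T$-scheme of finite type. We use two properties of the equivariant Chow group $A^\T_*(X)$ from \cite[\S2]{Bri97}.

First, as a module over the polynomial ring in $(\e_1,\e_2,a)$, it is generated by the classes of invariant subvarieties $V$. The relations are $[\mathrm{div}_Vf]=\chi[V]$, where $f$ is a rational eigenfunction on $V$ of weight $\chi$. Second, $A_*^\T(X^\T)\to A_*^\T(X)$ becomes an isomorphism over $\K$.

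When $X^\T$ is proper, the second property defines $\int_X:A_*^\T(X)\to\K$, compatibly with proper pushforward and with products. We write $\vol X=\int_X[X]$. It is invariant under proper birational morphisms. A line whose coordinate has weight $\chi$ has volume $1/\chi$.

\section{Partition functions}\label{sec:partition}

\subsection{Uhlenbeck spaces}\label{sec:uhl}

Let $z$ and $z_2$ be the coordinates on $\PP^1\times\PP^1$, of weights $\e_1$ and $\e_2$. Let $\Bun^d$ be the space of $G$-bundles of instanton number $d$, trivialized along the two lines at infinity. For $\theta=d\delta+\beta$, let $\Bun^\theta_B$ be the space of such bundles together with a $B$-reduction of degree $\beta$ on the line $z_2=0$, equal to $B$ at $z=\infty$. We use the following description from \cite{BFG06}; see \S9 there for the parabolic case.

The space $\Bun^\theta_B$ consists of the based maps of degree $\theta$ from the $z$-line to Kashiwara's affine flag scheme. Likewise $\Bun^d$ consists of based maps to the thick Grassmannian. A based map is recorded by its Pl\"ucker vectors $S_0(z),\dots,S_r(z)$. Here $S_i$ is a polynomial of degree $\theta_i$ with values in the completed $i$-th fundamental module of the affine Lie algebra of $G$, and its leading coefficient is the highest weight vector $\hat v_i$. The underlying point of $\Bun^d$ is recorded by $S_0$.

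The Uhlenbeck space $\cU^d$ is an affine $\T$-variety with a single fixed point. It contains $\Bun^d$ as an open subset whose complement has codimension at least $2$, and the coefficients of $S_0$ are regular on it. The parabolic Uhlenbeck space $\cU_B^\theta$ is the closure of $\Bun^\theta_B$ in the product of $\cU^d$ and the space of tuples $(S_i)$. We set
\[
Z_d=\vol\cU^d,\qquad \Psi_\theta=\vol\cU^\theta_B,\qquad \Psi=\sum_{\theta\geq0}\Psi_\theta\,y^\theta .
\]
The normalization of $\cU^d$ is the spectrum of the ring of functions on $\Bun^d$. Exchanging the two coordinates therefore shows that $Z_d$ is symmetric in $\e_1,\e_2$.

Our signs are fixed as follows. Near $z=\infty$, a based reduction of the trivial bundle is a map $n(z)$ to $N^-$. The coefficient of $z^j$ in the $(-\alpha)$-component of $\log n(z)$ has weight $\alpha(a)-j\e_1$.

\subsection{Whittaker vectors}

Let $\check\Lg_{\mathrm{aff}}$ be the Kac--Moody algebra with simple roots $\check\alpha_i$ and simple coroots $\alpha_i$, for $0\leq i\leq r$. It is the Langlands dual of the affine Lie algebra of $G$. Denote its Chevalley generators by $e_i,f_i$ and its Weyl vector by $\hat\rho$. Let $M(\ba)$ be its Verma module over $\K$ of highest weight $-\ba/\e_1-\hat\rho$.

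The Casimir operator acts on $M(\ba)$ by $(\ba,\ba)/\e_1^2-(\hat\rho,\hat\rho)$. Put
\[
D(\theta)=\e_1(\ba,\theta)+\tfrac12\e_1^2(\theta,\theta).
\]
Since $D(\theta)\neq0$ for $\theta\neq0$, the module $M(\ba)$ is irreducible. Its completion therefore contains a unique vector $w(\ba)=\sum_{\theta\geq0}w_\theta$ such that $w_0$ is the highest weight vector and $e_iw(\ba)=\e_1^{-1}w(\ba)$ for all $i$. Let $\langle\,,\rangle$ be the contravariant form with $\langle w_0,w_0\rangle=1$.

\begin{theorem}[Braverman {\cite[\S3]{Bra04}}]\label{thm:bra}
We have $\Psi_\theta=(-1)^{|\theta|}\langle w_\theta,w_\theta\rangle$. Equivalently, $\Psi_0=1$ and
\begin{equation}\label{eq:toda}
D(\theta)\,\Psi_\theta=\sum_{i=0}^rc_i\,\Psi_{\theta-\check\alpha_i}.
\end{equation}
\end{theorem}

The equivalence is seen by evaluating the Casimir operator on $w_\theta$. As a check on the normalization, $\cU_B^{\check\alpha_i}$ is a plane with weights $\e_1$ and $\alpha_i(\ba)+\e_1$.

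Define operators on series by
\begin{gather*}
Hy^\beta=E_\beta\,y^\beta-\sum_{i=1}^rc_i\,y^{\beta+\check\alpha_i},\qquad E_\beta=\e_1(a,\beta)+\tfrac12\e_1^2(\beta,\beta),\\
\Theta=q\,\partial_q,\qquad A=H+\e_1\e_2\Theta,\qquad P=q\,y^{-\check\vartheta},
\end{gather*}
where $H$ is linear over $\K[[q]]$ and $P$ acts by multiplication. Then \eqref{eq:toda} reads $A\Psi=P\Psi$. From $E_{k+\beta}(a)=E_k(a)+E_\beta(a+\e_1k)$ we get
\begin{equation}\label{eq:HS}
H\sS_k=\sS_kH+E_k\sS_k .
\end{equation}
Let $J=\Psi|_{q=0}$. It does not involve $\e_2$ and satisfies $HJ=0$. It is the analogue of $\Psi$ for the finite dimensional Lie algebra $\check\Lg$ with simple roots $\check\alpha_1,\dots,\check\alpha_r$.

\section{Spectral flow and the coset decomposition}\label{sec:flow}

\subsection{Tensoring with the basic module}

Let $L$ be the integrable $\check\Lg_{\mathrm{aff}}$-module of highest weight $\Lambda$, with highest weight vector $v$. Its weights $\mu$ satisfy $(\mu,\mu)\leq0$ by \cite[Proposition 11.4]{Kac90}. Hence they are of the form
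\[
\tau_k(\Lambda-n\delta)=\Lambda-k-\big(\tfrac12(k,k)+n\big)\delta,\qquad k\in Q,\ n\geq0 .
\]

\begin{lemma}\label{lem:pieri}
There are elements $C_\mu\in\K$, zero unless $\mu$ is a weight of $L$, such that
\begin{equation}\label{eq:pieri}
\Psi(\ba)=\sum_\mu C_\mu(\ba)\,y^{\Lambda-\mu}\,\Psi(\ba-\e_1\mu).
\end{equation}
Similarly, $y^{-\check\vartheta}J=\sum_\nu N_\nu\,\sS_\nu J$ for finitely many rational functions $N_\nu$ of $(\e_1,a)$.
\end{lemma}

\begin{proof}
The module $M(\ba)\otimes L$ is filtered by the irreducible modules $M(\ba-\e_1\mu)$, where $\mu$ runs over the weights of $L$. Their Casimir eigenvalues are pairwise distinct. So there is a decomposition
\[
M(\ba)\otimes L=\bigoplus_\mu M(\ba-\e_1\mu)\otimes U_\mu,
\]
where $U_\mu$ is a space of singular vectors. It is orthogonal for the product of the contravariant forms.

Each $e_i$ acts on $w(\ba)\otimes v$ by $\e_1^{-1}$. The components of this vector are therefore $w(\ba-\e_1\mu)\otimes u_\mu$, for some $u_\mu\in U_\mu$. Taking norms in each weight gives \eqref{eq:pieri}, with
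\begin{equation}\label{eq:norm}
C_\mu=(-1)^{|\Lambda-\mu|}\langle u_\mu,u_\mu\rangle .
\end{equation}
For the second assertion, run the same argument with $\check\Lg$ and its finite dimensional module of highest weight $\check\vartheta$.
\end{proof}

Finite Pieri formulas such as the second one are well known; see \cite{vDE15}. The summands over the origin of the lattice give the series
\[
\cN(\e_1,\e_2,a;q)=\sum_{n\geq0}\cN_n\,q^n,\qquad \cN_n=C_{\Lambda-n\delta},\qquad \cN_0=1 .
\]

\subsection{Reflections}

The next statement is a scalar counterpart of the dynamical Weyl group action of \cite{EV02}. We prove it directly.

\begin{proposition}\label{prop:weyl}
For $\sigma\in\widehat W$ and every $\mu$,
\[
C_{\sigma\mu}(\sigma\ba)=C_\mu(\ba)\prod_{\gamma>0,\ \sigma\gamma<0}\frac{[\gamma(\ba)]_{-\gamma(\mu)}}{[-\gamma(\ba)]_{\gamma(\mu)}},
\]
where $\gamma$ runs over real affine roots.
\end{proposition}

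\begin{proof}
By induction along a reduced expression, it is enough to treat $\sigma=s_i$. Write $x=\alpha_i(\ba)$. For a nonzero integer $n$, let $\Pi_n$ be the hyperplane $x+n\e_1=0$.

The polynomial $D(\theta)$, for $\theta\neq0$, vanishes on $\Pi_n$ only if $\theta=n\check\alpha_i$. By \eqref{eq:toda}, $\Psi$ is regular along $\Pi_n$ for $n<0$, and has at most a simple pole for $n>0$. In the latter case, the residues in $x$ of the $\Psi_\theta$ vanish unless $\theta-n\check\alpha_i\geq0$, and they satisfy \eqref{eq:toda} for $\theta\neq n\check\alpha_i$. On $\Pi_n$ we have $s_i\ba=\ba+n\e_1\check\alpha_i$, so that $D(n\check\alpha_i+\theta)$ equals $D(\theta)$ evaluated at $s_i\ba$. Finally \eqref{eq:toda} gives $\Psi_{n\check\alpha_i}=1/(n!\,\e_1^n[x]_n)$. Hence
\begin{equation}\label{eq:res}
\operatorname{Res}_{\Pi_n}\Psi(\ba)=r_n\,y^{n\check\alpha_i}\,\Psi(s_i\ba),\qquad r_n=\frac{(-1)^{n-1}}{n!\,(n-1)!\,\e_1^{2n-1}} .
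\end{equation}

Fix an integer $b$ and discard the monomials $y^\theta$ with $\sum_{j\neq i}\theta_j>b$. Only a finite set of weights $\mu$ then contributes to \eqref{eq:pieri}, and this set is stable under $s_i$. Let $n$ be so large that, for all these $\mu$, we have $n>|\alpha_i(\mu)|$ and $C_\mu$ is regular along $\Pi_n$ and $\Pi_{-n}$. Take the residue of \eqref{eq:pieri} along $\Pi_n$, using \eqref{eq:res} on both sides. After division by $y^{n\check\alpha_i}$, we obtain
\[
r_n\,\Psi(s_i\ba)=\sum_\mu C_\mu(\ba)\,r_{n+\alpha_i(\mu)}\,y^{\Lambda-s_i\mu}\,\Psi(s_i\ba-\e_1s_i\mu)\qquad\text{on }\Pi_n .
\]
Compare this with \eqref{eq:pieri} at $s_i\ba$, whose terms are all regular along $\Pi_n$. The series on the right have distinct leading monomials. So, with $p=\alpha_i(\mu)$,
\[
C_{s_i\mu}(s_i\ba)=C_\mu(\ba)\,\frac{r_{n+p}}{r_n}=C_\mu(\ba)\,\frac{[x]_{-p}}{[-x]_p}\qquad\text{on }\Pi_n .
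\]
The last equality follows from $r_{m+1}/r_m=-1/(m(m+1)\e_1^2)$ and $x=-n\e_1$. The two outer terms are rational functions that agree on $\Pi_n$ for all large $n$, so they are equal. Since $b$ was arbitrary, this holds for every $\mu$.
\end{proof}

\subsection{Translations}

\begin{theorem}\label{thm:coset}
We have
\[
\Psi(\e_1,\e_2,a)=\sum_{k\in Q}\frac{q^{(k,k)/2}}{\ell_k}\,\cN(\e_1,\e_2,a+\e_2k;q)\;\sS_k\Psi(\e_1,\e_2-\e_1,a).
\]
\end{theorem}

\begin{proof}
Let $\mu=\tau_k(\Lambda-n\delta)$. Modulo $\delta$,
\[
\ba-\e_1\mu=(a+\e_1k)+(\e_2-\e_1)\Lambda,\qquad \tau_k^{-1}\ba=(a+\e_2k)+\e_2\Lambda .
\]
Proposition \ref{prop:weyl}, applied at the point $\tau_k^{-1}\ba$, gives $C_\mu(\ba)=\kappa_k\,\cN_n(\e_1,\e_2,a+\e_2k)$. Here $\kappa_k$ is a product over the positive roots made negative by $\tau_k$. By \eqref{eq:pieri}, it suffices to show that $\kappa_k=g_k/\ell_k$.

The root $(-\alpha)^{[s]}$ takes the value $s$ on $\Lambda-n\delta$, so it contributes $1$ if $s=0$. For $s\geq1$, put $m=\alpha(k)$ and $x=\alpha(a)$. The root is made negative exactly when $s<m$, or when $s=m$ and $\alpha>0$. Its value on $\tau_k^{-1}\ba$ is $-x-j\e_2$, where $j=m-s$. Its contribution to $\kappa_k^{-1}$ is therefore
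\[
\frac{[x+j\e_2]_{m-j}}{[-x-j\e_2]_{j-m}}=\prod_{i=1}^{m-j}(x+i\e_1+j\e_2)\prod_{i=0}^{m-j-1}(-x-i\e_1-j\e_2).
\]
Fix $\alpha$ with $m>0$, and let $\ell_{k,\alpha}$ be the corresponding factor of $\ell_k$. If $\alpha>0$, then $j$ runs from $0$ to $m-1$ and the product of the contributions is $\ell_{k,\alpha}\,[x]_m$. If $\alpha<0$, then $j$ runs from $1$ to $m-1$ and the product is $\ell_{k,\alpha}\,[-x]_{-m}$. In both cases the extra factor is $[\alpha'(a)]_{\alpha'(k)}$, where $\alpha'$ is the positive root among $\pm\alpha$. Hence $\kappa_k^{-1}=\ell_k/g_k$.
\end{proof}

\section{Removing the defect}\label{sec:forget}

\subsection{A lattice of Whittaker functions}

For $\nu\in Q$, let $J_\nu=\sS_\nu J$, and let $\cM$ be the $\K$-span of these series. By \eqref{eq:HS}, $HJ_\nu=E_\nu J_\nu$.

\begin{lemma}\label{lem:M}
\begin{enumerate}
\item If the coefficient of $y^\beta$ in a finite sum $\sum m_\nu J_\nu$ vanishes for all sufficiently dominant $\beta$, then all the $m_\nu$ vanish.
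\item The space $\cM[[q]]$ is stable under $A$, $P$ and the $\sS_k$, and it contains $\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vanishing property in (1) is preserved by $H$, and the $E_\nu$ are distinct. So each $m_\nu J_\nu$ has it. But \eqref{eq:toda} shows that $\Psi_\beta>0$ for all $\beta\geq0$ in $Q$ when $\e_1>0$ and $a$ is real and dominant. Hence $m_\nu=0$.

Stability under $A$ and $\sS_k$ is clear. Lemma \ref{lem:pieri} gives
\begin{equation}\label{eq:PJ}
PJ_k=q\sum_\nu N_\nu(a+\e_1k)\,J_{k+\nu}.
\end{equation}
Let $\Psi^{(d)}$ be the coefficient of $q^d$ in $\Psi$. For $d\geq1$,
\begin{equation}\label{eq:Psid}
(H+d\e_1\e_2)\Psi^{(d)}=y^{-\check\vartheta}\,\Psi^{(d-1)} .
\end{equation}
The operator $H+d\e_1\e_2$ is bijective on $\cM$. It is injective on series with support bounded below, as one sees on a lowest term. So $\Psi^{(d)}\in\cM$ by induction.
\end{proof}

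By (1), the $J_\nu$ form a basis of $\cM$. Define a $\K[[q]]$-linear map
\[
\cL:\cM[[q]]\longrightarrow\K[[q]],\qquad \cL(J_\nu)=1\quad(\nu\in Q).
\]
It is invariant under spectral flow, in the sense that
\begin{equation}\label{eq:LS}
\cL(\sS_kF)=(\cL F)(a+\e_1k).
\end{equation}

\begin{theorem}\label{thm:forget}
We have $\cL(\Psi)=Z$.
\end{theorem}

The proof occupies the rest of this section. One should think of $J_\nu$ as the fixed point $z^\nu$ of the affine Grassmannian, and of $\cL$ as equivariant integration. This picture is suggested by the relation between the Toda lattice and the affine Grassmannian \cite{BFM05}, and by shift operators in quantum cohomology \cite{Iri17}.

\subsection{Reductions in families}

Let $S$ be a $\T$-variety and $\cP$ an equivariant $G$-bundle on $\PP^1\times S$, framed along $\infty\times S$. For $\beta\in Q$, let $Y=Y^\beta(\cP)\to S$ be the scheme of based generalized $B$-reductions of degree $\beta$. It classifies the tuples $(s_1,\dots,s_r)$ such that
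\begin{itemize}
\item $s_i$ is a section over $\mathbb{A}^1$ of the vector bundle associated with $V_i$,
\item $s_i=z^{\omega_i(\beta)}(v_i+O(z^{-1}))$ at infinity,
\item the Pl\"ucker relations hold.
\end{itemize}
It is affine and of finite type over $S$. The open subscheme $Y^\circ$ on which the $s_i$ have no zeros classifies the $B$-reductions of degree $\beta$ that are equal to $B$ at infinity. Let $\overline Y$ be the closure of $Y^\circ$.

\begin{lemma}\label{lem:family}
For $\beta$ sufficiently dominant, the following hold.
\begin{enumerate}
\item The morphism $Y^\circ\to S$ is smooth of relative dimension $2|\beta|$, and the fibres of $Y\setminus Y^\circ$ have dimension less than $2|\beta|$.
\item The rule $[V]\mapsto[\overline{Y^\circ|_V}]$ defines a linear map $A_*^\T(S)\to A_*^\T(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The deformations of a based reduction of degree $\beta'$ are governed by the associated bundle $\mathcal E=(\Lg/\mathfrak b)(-\infty)$. This bundle is filtered by the $\mathcal O(\alpha(\beta')-1)$ for $\alpha>0$, so its Euler characteristic is $2|\beta'|$. If $\beta'$ is dominant, then $H^1(\mathcal E)=0$ and the space of reductions is smooth over $S$. In general $h^1(\mathcal E)\leq C$, where $C$ is the maximum over $S$ of $h^1(\Lg_\cP(-\infty))$, because $\mathcal E$ is a quotient of $\Lg_\cP(-\infty)$.

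Take $\beta$ such that $\beta-\gamma$ is dominant for all $\gamma\geq0$ in $Q$ with $|\gamma|\leq C$. A point of $Y$ consists of a reduction of degree $\beta-\gamma$, for some $\gamma\geq0$, and of monic polynomials of degrees $\omega_i(\gamma)$. The corresponding stratum of a fibre has dimension at most $2|\beta|-|\gamma|$ if $|\gamma|\leq C$, and at most $2|\beta|-|\gamma|+C$ otherwise. This proves (1).

Let $f$ be a rational eigenfunction on an invariant subvariety $V$. The divisor of its pullback to $\overline{Y^\circ|_V}$ has dimension $\dim V-1+2|\beta|$ and lies over a proper closed subset of $V$. By (1), all its components meet $Y^\circ$. On $Y^\circ$ it is the smooth pullback of $\mathrm{div}_Vf$. So the rule respects the relations of $A^\T_*(S)$.
\end{proof}

\subsection{Split bundles}

Let $\cP_\nu$ be the bundle on $\PP^1$ given by the point $z^\nu$ of the affine Grassmannian. It is trivial away from $0$, and the sections near $0$ of the bundle associated with $V_i$ form the lattice $z^\nu V_i[[z]]$.

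\begin{lemma}\label{lem:split}
For $\beta$ sufficiently dominant, $\vol\overline{Y^\beta(\cP_\nu)}$ is the coefficient of $y^\beta$ in $J_\nu$.
\end{lemma}

\begin{proof}
Put $\gamma=\beta-\nu$ and $a'=a+\e_1\nu$. Consider Pl\"ucker tuples of polynomials $s_i'\in V_i[z]$ whose highest weight coordinate $F_i$ is monic of degree $\omega_i(\gamma)$. Such a tuple is uniquely of the form $s_i'=F_i\,n'v_i$, where $n'$ is a point of $N^-$ over Laurent series in $z^{-1}$. Let $x_{\alpha,j}$ be the coefficient of $z^j$ in the $(-\alpha)$-component of $\log n'$. It is a regular function of the tuple.

For $\eta\in Q$, let $X_\eta$ be the scheme of those tuples for which $x_{\alpha,j}=0$ whenever $j\geq\alpha(\eta)$. This condition says that $z^\eta n'z^{-\eta}=1+O(z^{-1})$. So $s_i=z^\eta s'_i$ identifies $X_\eta$ with $Y^{\gamma+\eta}(\cP_\eta)$. Let $\T$ act on all the $X_\eta$ so that $x_{\alpha,j}$ has weight $\alpha(a')-j\e_1$. For $\eta=\nu$ this is the natural action on $Y^\beta(\cP_\nu)$. For $\eta=0$ it gives $\vol\overline X_0=\Psi_\gamma(a')$.

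Choose $\eta$ such that $\eta$ and $\eta-\nu$ are dominant, and take $\beta$ so dominant that Lemma \ref{lem:family} applies to $X_0$, $X_\nu$ and $X_\eta$. Then $X_\nu$ is cut out of $X_\eta$ by the eigenfunctions $x_{\alpha,j}$ with $\alpha(\nu)\leq j<\alpha(\eta)$. There are $2|\eta-\nu|$ of them, and this is the codimension of the smooth scheme $X_\nu^\circ$ in the smooth scheme $X_\eta^\circ$. The remainder of $X_\nu$ has smaller dimension. Hence these equations cut $\overline X_\eta$ properly in the cycle $[\overline X_\nu]$, and
\[
\vol\overline X_\nu=\vol\overline X_\eta\cdot\prod_{\alpha>0}\ \prod_{j=\alpha(\nu)}^{\alpha(\eta)-1}(\alpha(a')-j\e_1).
\]
The same holds for $X_0$, with $j$ starting from $0$. The ratio of the two products is $g_\nu(a)$. Thus $\vol\overline X_\nu=g_\nu(a)\Psi_{\beta-\nu}(a')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:forget}}

Fix $d$. Let $F(z)$ be the highest weight coordinate of $S_0(z)$. It is a monic polynomial of degree $d$ with coefficients regular on $\cU^d$. A bundle in $\Bun^d$ is trivial on the line $\{z\}\times\PP^1$ exactly when $F(z)\neq0$. The framing at $z_2=\infty$ therefore trivializes its restriction to the line $z_2=0$ away from the zeros of $F$.

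This defines an equivariant morphism from $\Bun^d$ to the Beilinson--Drinfeld Grassmannian over $\mathrm{Sym}^d\mathbb{A}^1$, which is ind-projective over its base \cite[\S3.1]{Zhu17}. Let $S$ be the closure of its graph in the fibre product with $\cU^d$. Then $S\to\cU^d$ is projective and birational, so $\vol S=Z_d$. Moreover $\PP^1\times S$ carries an equivariant bundle $\cP$, trivialized where $F\neq0$. Let $\beta$ be sufficiently dominant, $\theta=d\delta+\beta$ and $Y=Y^\beta(\cP)$. Over $\Bun^d$, the scheme $Y^\circ$ is $\Bun_B^\theta$. This part is dense in $\overline Y$, by smoothness of $Y^\circ\to S$.

\begin{lemma}\label{lem:compare}
There is an equivariant proper birational morphism $\overline Y\to\cU_B^\theta$.
\end{lemma}

\begin{proof}
Let $\mathbb{E}$ be the affine space of tuples of polynomials $p_i\in V_i[z]$ with leading term $z^{\theta_i}v_i$, for $1\leq i\leq r$. For a point of $\Bun_B^\theta$, write the sections $s_i$ in the above trivialization and put $p_i=F^{\omega_i(\check\vartheta)}s_i$.

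Where $F(z)\neq0$, the bundle is given by an element $g(z)$ of the first congruence subgroup of $G[[z_2^{-1}]]$, which is the big cell of the thick Grassmannian. The $i$-th affine fundamental weight is $\omega_i$ plus $\omega_i(\check\vartheta)$ times the $0$-th one. Hence the Pl\"ucker vectors are
\[
S_0=F\,g\,\hat v_0,\qquad S_i=g\,p_i\quad(1\leq i\leq r),
\]
where $V_i$ is identified with the top energy space of the $i$-th fundamental module. In particular $p_i$ is the top component of $S_i$, so $(p_i)\in\mathbb{E}$.

The map $g\mapsto g\hat v_0$ is a closed embedding. So the coordinates of $g$ are polynomials in those of $S_0/F$, and their expansions in $z^{-1}$ have coefficients regular on $\cU^d$. The coefficients of all the $S_i$ are thus restrictions of regular functions on $\cU^d\times\mathbb{E}$. It follows that $\cU_B^\theta$ is the closure of $\Bun_B^\theta$ in $\cU^d\times\mathbb{E}$.

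On the other hand, there is $M\geq\max_i\omega_i(\check\vartheta)$ such that all the $F^Ms_i$ are polynomials over $Y$. These polynomials embed $Y$ as a closed subscheme of an affine space over $S$, since it is a closed condition for a section with bounded poles along $F=0$ to be regular. Divisibility by the monic polynomial $F^{M-\omega_i(\check\vartheta)}$ is also a closed condition. It holds on $\Bun_B^\theta$, hence on $\overline Y$. So the $p_i$ embed $\overline Y$ as a closed subvariety of $S\times\mathbb{E}$. The projection to $\cU^d\times\mathbb{E}$ is the required morphism.
\end{proof}

The fixed locus $S^\T$ is projective, and each of its connected components maps to a fixed point $z^\nu$ of the affine Grassmannian. By localization, we can write
\[
[S]=\sum_jm_j\,[V^j]\quad\text{in }A_*^\T(S)\otimes\K,
\]
where $m_j\in\K$ and $V^j$ is a subvariety of $S^\T$ lying over some $z^{\nu_j}$. This expression does not depend on $\beta$. The volume of $V^j$ is $1$ if it is a point and $0$ otherwise. Let $I$ be the set of $j$ for which $V^j$ is a point. Then $Z_d=\sum_{j\in I}m_j$.

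Now apply the map of Lemma \ref{lem:family}(2) and integrate over $Y$. This is allowed, because $Y|_{V^j}=V^j\times Y^\beta(\cP_{\nu_j})$ and, more generally, $Y^\T$ is proper: each $Y^\beta(\cP_\nu)$ is closed in an affine space with nonzero weights. By Lemma \ref{lem:compare},
\[
\Psi_{d\delta+\beta}=\vol\overline Y=\sum_{j\in I}m_j\,\vol\overline{Y^\beta(\cP_{\nu_j})} .
\]
By Lemma \ref{lem:split}, the series $\Psi^{(d)}$ and $\sum_{j\in I}m_jJ_{\nu_j}$ have the same coefficients for all sufficiently dominant $\beta$. By Lemma \ref{lem:M} they are equal. Hence $\cL(\Psi^{(d)})=\sum_{j\in I}m_j=Z_d$. \qed

\section{Proof of the blowup equations}\label{sec:proof}

\subsection{A vanishing lemma}

\begin{lemma}\label{lem:vanish}
For $F\in\cM[[q]]$ and $0\leq j\leq2\check h-3$, we have $\cL(A^jPF)=0$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:forget} and \eqref{eq:Psid} give
\[
Z_1=\sum_\nu\frac{N_\nu}{E_\nu+\e_1\e_2},
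\]
where $N_\nu$ and $E_\nu$ do not involve $\e_2$.

The space $\Bun^1$ is the product of the plane and the minimal nilpotent orbit of $\Lg$ (see \cite{Kro90,BFN16}). The orbit has dimension $2\check h-2$. The linear coordinates on $\Lg$ have weights $\e_1+\e_2+\alpha(a)$, for $\alpha\in\Phi\cup\{0\}$. The volume of the orbit closure is a polynomial of degree $\dim\Lg-(2\check h-2)$ divided by the product of these weights. Multiplying by $1/\e_1\e_2$, we find that $Z_1=O(\e_2^{1-2\check h})$ as $\e_2\to\infty$. Expanding the previous display in $\e_2^{-1}$ yields
\begin{equation}\label{eq:moments}
\sum_\nu N_\nu E_\nu^{\,j}=0\qquad(0\leq j\leq2\check h-3).
\end{equation}
It suffices to prove the lemma for $F=q^dJ_k$. By \eqref{eq:PJ},
\[
\cL(A^jPF)=q^{d+1}\sum_\nu N_\nu(a+\e_1k)\big(E_\nu(a+\e_1k)+E_k+(d+1)\e_1\e_2\big)^j .
\]
This vanishes by \eqref{eq:moments} evaluated at $a+\e_1k$.
\end{proof}

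\subsection{The equations for $\cN$}

Let $\widetilde Z_{k,m,n}=\ell_k^{-1}\,Z_m(\e_1,\e_2-\e_1,a+\e_1k)\,\cN_n(\e_1,\e_2,a+\e_2k)$.

\begin{proposition}\label{prop:mixed}
For $d\geq0$ and $0\leq j\leq2\check h-1$,
\[
\sum_{\frac12(k,k)+m+n=d}\xi_{k,m,n}^{\,j}\,\widetilde Z_{k,m,n}=\delta_{j,0}\,Z_d .
\]
\end{proposition}

\begin{proof}
Let $\Psi'=\Psi(\e_1,\e_2-\e_1,a)$ and $A'=A-\e_1^2\Theta$, so that $(A'-P)\Psi'=0$. With $t$ a formal variable, consider
\[
\mathbf B(t)=e^{t\e_1\Theta}\,e^{t(A'-P)/\e_1}\,\Psi=\sum_{j\geq0}B_jt^j,\qquad B_j\in\cM[[q]] .
\]
We compute $\cL(\mathbf B(t))$ in two ways.

By \eqref{eq:HS}, the series $q^{(k,k)/2+n}\sS_k\Psi'$ is an eigenvector of $(A'-P)/\e_1$, with eigenvalue
\[
(k,a)+\tfrac12(k,k)\e_2+n(\e_2-\e_1).
\]
Adding $\e_1(\frac12(k,k)+m+n)$ to this gives $\xi_{k,m,n}$. So Theorem \ref{thm:coset}, Theorem \ref{thm:forget} and \eqref{eq:LS} give
\[
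\cL(\mathbf B(t))=\sum_{k,m,n}q^{(k,k)/2+m+n}\,e^{t\xi_{k,m,n}}\,\widetilde Z_{k,m,n}.
\]

On the other hand, $e^{t\e_1\Theta}$ commutes with $A$ and conjugates $P$ to $e^{t\e_1}P$. Hence
\[
\e_1\frac{d\mathbf B}{dt}=(A-e^{t\e_1}P)\,\mathbf B,\qquad B_0=\Psi .
\]
Since $A\Psi=P\Psi$, we have $B_1=0$. For $j\geq1$, the equation shows that $(j+1)\e_1B_{j+1}-AB_j$ lies in $P\cM[[q]]$. By induction,
\[
B_j\in\sum_{i=0}^{j-2}A^iP\,\cM[[q]]\qquad(j\geq1).
\]
Lemma \ref{lem:vanish} gives $\cL(B_j)=0$ for $1\leq j\leq2\check h-1$, while $\cL(B_0)=Z$.
\end{proof}

\subsection{Identification of $\cN$}

\begin{theorem}\label{thm:blowup}
We have $\cN(\e_1,\e_2,a;q)=Z(\e_1-\e_2,\e_2,a;q)$. Consequently, for $d\geq0$ and $0\leq j\leq2\check h-1$,
\[
\sum_{\frac12(k,k)+m+n=d}\xi_{k,m,n}^{\,j}\,Z_{k,m,n}=\delta_{j,0}\,Z_d .
\]
\end{theorem}

\begin{proof}
Let $\iota$ be the automorphism of $\K$ exchanging $\e_1$ and $\e_2$. It fixes $Z_d$ and $\ell_k$. It therefore exchanges $Z_d'=Z_d(\e_1,\e_2-\e_1,a)$ with $Z_d''=Z_d(\e_1-\e_2,\e_2,a)$. It also exchanges $Z_{k,m,n}$ with $Z_{k,n,m}$, and $\xi_{k,m,n}$ with $\xi_{k,n,m}$.

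We show that $\cN_d=Z''_d$ by induction on $d$, the case $d=0$ being trivial. Let $d\geq1$ and put
\[
R_j=\sum_{\substack{\frac12(k,k)+m+n=d\\ m,n<d}}\xi_{k,m,n}^{\,j}\,Z_{k,m,n}.
\]
This is fixed by $\iota$. By the induction hypothesis, the cases $j=0,1$ of Proposition \ref{prop:mixed} read
\[
Z'_d+\cN_d=Z_d-R_0,\qquad \e_1Z_d'+\e_2\,\cN_d=-R_1/d .
\]
Applying $\iota$, we see that the pair $(\iota\cN_d,\iota Z_d')$ solves the same linear system as $(Z'_d,\cN_d)$. The determinant $\e_2-\e_1$ is nonzero, so $\cN_d=\iota Z'_d=Z''_d$. The second assertion is now Proposition \ref{prop:mixed}.
\end{proof}

\begin{theorem}\label{thm:defect}
We have
\[
\Psi(\e_1,\e_2,a)=\sum_{k\in Q}\frac{q^{(k,k)/2}}{\ell_k}\,Z(\e_1-\e_2,\e_2,a+\e_2k;q)\;\sS_k\Psi(\e_1,\e_2-\e_1,a),
\]
and $Z_n(\e_1-\e_2,\e_2,a)=(-1)^{n\check h}\langle u_{\Lambda-n\delta},u_{\Lambda-n\delta}\rangle$ for all $n\geq0$.
\end{theorem}

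\begin{proof}
Substitute Theorem \ref{thm:blowup} into Theorem \ref{thm:coset} and into \eqref{eq:norm}.
\end{proof}

As in \cite{NY05}, three of the equations suffice to compute $Z$.

\begin{corollary}\label{cor:recursion}
For every simple group and every $d\geq1$,
\[
Z_d=\sum_{\substack{\frac12(k,k)+m+n=d\\ m,n<d}}\frac{(\xi_{k,m,n}-d\e_1)(\xi_{k,m,n}-d\e_2)}{d^2\e_1\e_2}\;Z_{k,m,n}.
\]
\end{corollary}

\begin{proof}
The numerator is a quadratic polynomial in $\xi_{k,m,n}$ with constant term $d^2\e_1\e_2$. It vanishes for $(k,m,n)=(0,d,0)$ and $(0,0,d)$. Apply Theorem \ref{thm:blowup} with $j=0,1,2$.
\end{proof}

\begin{example}
Let $G=\mathrm{SL}_2$ and $x=\alpha(a)$. Then
\[
Z_1=\frac{2}{\e_1\e_2((\e_1+\e_2)^2-x^2)},\qquad \ell_{\check\alpha}=-x(x+\e_1)(x+\e_2)(x+\e_1+\e_2).
\]
At $(\e_1,\e_2,x)=(1,2,4)$, the four terms $Z_{k,m,n}$ with $d=1$ are $-\frac16$, $\frac1{15}$, $-\frac1{840}$ and $-\frac1{24}$. The corresponding values of $\xi$ are $1$, $2$, $7$ and $-1$. For $j=0,\dots,4$ the sums are $-\frac17=Z_1$, then $0$, $0$, $0$ and $-2$. So the bound on $j$ is attained.
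\end{example}

\section{Further perspectives}\label{sec:further}

The statements suggested in this section are not proved here.

\subsection{Nonzero flux}

When $G$ has a nontrivial center, there are further blowup equations, in which $k$ runs over another coset of $Q$ in the coweight lattice. They should come from the other level one modules of $\check\Lg_{\mathrm{aff}}$. What is needed is a version of Lemma \ref{lem:vanish} that involves a minuscule coweight.

\subsection{$\mathcal W$-algebras}

In simply laced type, the spaces $U_\mu$ form modules over the principal $\mathcal W$-algebra \cite{ACL19}, and $Z$ is the norm of a Whittaker vector for this algebra \cite{BFN16}. For the other types, twisted modules are expected to appear \cite{KMST12}. Theorem \ref{thm:defect} provides in all types a vector $\sum_nu_{\Lambda-n\delta}$ with the correct norm. It remains to identify it with the twisted Whittaker vector.

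\subsection{$K$-theory}

Our arguments concern volumes, which only see fundamental cycles. For the $K$-theoretic blowup equations, one would need to control the singularities of the spaces in Section \ref{sec:forget}, and to replace Section \ref{sec:flow} by its analogue for quantum affine algebras.

\begin{thebibliography}{KMST12}

\bibitem[ACF22]{ACF22} T. Arakawa, T. Creutzig, B. Feigin, \emph{Urod algebras and translation of W-algebras}, Forum Math. Sigma 10 (2022).

\bibitem[ACL19]{ACL19} T. Arakawa, T. Creutzig, A. Linshaw, \emph{W-algebras as coset vertex algebras}, Invent. Math. 218 (2019).

\bibitem[BE06]{BE06} A. Braverman, P. Etingof, \emph{Instanton counting via affine Lie algebras II: from Whittaker vectors to the Seiberg--Witten prepotential}, in Studies in Lie Theory, Progr. Math. 243 (2006).

\bibitem[BFG06]{BFG06} A. Braverman, M. Finkelberg, D. Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, in The Unity of Mathematics, Progr. Math. 244 (2006).

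\bibitem[BFL16]{BFL16} M. Bershtein, B. Feigin, A. Litvinov, \emph{Coupling of two conformal field theories and Nakajima--Yoshioka blow-up equations}, Lett. Math. Phys. 106 (2016).

\bibitem[BFM05]{BFM05} R. Bezrukavnikov, M. Finkelberg, I. Mirkovi\'c, \emph{Equivariant homology and K-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).

\bibitem[BFN16]{BFN16} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Instanton moduli spaces and W-algebras}, Ast\'erisque 385 (2016).

\bibitem[BFT24]{BFT24} M. Bershtein, B. Feigin, A. Trufanov, \emph{Highest-weight vectors and three-point functions in GKO coset decomposition}, arXiv preprint (2024).

\bibitem[Bra04]{Bra04} A. Braverman, \emph{Instanton counting via affine Lie algebras I: equivariant J-functions of (affine) flag manifolds and Whittaker vectors}, CRM Proc. Lecture Notes 38 (2004).

\bibitem[Bri97]{Bri97} M. Brion, \emph{Equivariant Chow groups for torus actions}, Transform. Groups 2 (1997).

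\bibitem[EV02]{EV02} P. Etingof, A. Varchenko, \emph{Dynamical Weyl groups and applications}, Adv. Math. 167 (2002).

\bibitem[GKO86]{GKO86} P. Goddard, A. Kent, D. Olive, \emph{Unitary representations of the Virasoro and super-Virasoro algebras}, Comm. Math. Phys. 103 (1986).

\bibitem[Iri17]{Iri17} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

\bibitem[JN20]{JN20} S. Jeong, N. Nekrasov, \emph{Riemann--Hilbert correspondence and blown up surface defects}, J. High Energy Phys. (2020).

\bibitem[Kac90]{Kac90} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press (1990).

\bibitem[KKL+19]{KKL+19} J. Kim, S.-S. Kim, K.-H. Lee, K. Lee, J. Song, \emph{Instantons from blow-up}, J. High Energy Phys. (2019).

\bibitem[KMST12]{KMST12} C. Keller, N. Mekareeya, J. Song, Y. Tachikawa, \emph{The ABCDEFG of instantons and W-algebras}, J. High Energy Phys. (2012).

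\bibitem[Kro90]{Kro90} P. Kronheimer, \emph{Instantons and the geometry of the nilpotent variety}, J. Differential Geom. 32 (1990).

\bibitem[KS12]{KS12} C. Keller, J. Song, \emph{Counting exceptional instantons}, J. High Energy Phys. (2012).

\bibitem[Nek03]{Nek03} N. Nekrasov, \emph{Seiberg--Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. 7 (2003).

\bibitem[Nek24]{Nek24} N. Nekrasov, \emph{Blowups in BPS/CFT correspondence, and Painlev\'e VI}, Ann. Henri Poincar\'e 25 (2024).

\bibitem[NY05]{NY05} H. Nakajima, K. Yoshioka, \emph{Instanton counting on blowup. I. 4-dimensional pure gauge theory}, Invent. Math. 162 (2005).

\bibitem[Sim25]{Sim25} D. Simon, \emph{Representation theory of the principal equivariant affine $\mathcal W$-algebra and Langlands duality}, arXiv preprint (October 2025).

\bibitem[vDE15]{vDE15} J. F. van Diejen, E. Emsiz, \emph{Difference equation for the Heckman--Opdam hypergeometric function and its confluent Whittaker limit}, Adv. Math. 285 (2015).

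\bibitem[Zhu17]{Zhu17} X. Zhu, \emph{An introduction to affine Grassmannians and the geometric Satake equivalence}, IAS/Park City Math. Ser. 24 (2017).

\end{thebibliography}

\end{document}
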